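\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\cD{\mathcal D}\def\cL{\mathcal L}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fg{\mathfrak g}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}
\def\hot{\widehat{\otimes}}\def\op{\mathrm{op}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\cyc}{cyc}

\title{On Lagrangian embeddings of connected sums in $\C^3$}
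\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study Lagrangian Floer theory twisted by local systems of infinite rank, which are built from skew fields so as to kill a given obstruction class. We use it to prove that the connected sum of two closed orientable irreducible $3$-manifolds with positive first Betti numbers has no Lagrangian embedding into $\C^3$. Our results exclude $T^3\#T^3$ and all connected sums of two orientable hyperbolic $3$-manifolds, and they determine which closed orientable $3$-manifolds with $b_1\le 2$ are Lagrangian in $\C^3$. No monotonicity is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A basic question in symplectic topology asks which manifolds embed as Lagrangian submanifolds of $\C^n$. We consider $n=3$, and all $3$-manifolds in our statements are closed, connected and orientable. Gromov \cite{Gro} showed that a Lagrangian has $b_1>0$, and Viterbo and Eliashberg \cite{EGH} showed that it is not hyperbolic. Fukaya \cite{Fuk} proved that the only prime examples are the products $S^1\times\Sigma_g$, and the chain level foundations of his argument were supplied by Irie \cite{Iri}. For monotone Lagrangians, Evans-K\k{e}dra \cite{EK} and Damian \cite{Dam2} reached the same conclusion without assuming primality.

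In the opposite direction, Ekholm-Eliashberg-Murphy-Smith \cite{EEMS} embedded $Y\#(S^1\times S^2)$ for every $Y$. This leaves the connected sums without an $S^1\times S^2$ summand. Fukaya's argument uses that the free loop space of an aspherical $3$-manifold has no homology above degree $3$, and the essential sphere in the neck destroys this property. Li \cite{Li} recently found an obstruction for Lagrangians with $\pi_2=0$, and records the cases of $T^3\#T^3$ and of connected sums of hyperbolic manifolds as open. We prove the following.

\begin{theorem}\label{thm:main}
Let $L$ be a $3$-manifold with no $S^1\times S^2$ summand and with at most two prime summands of positive first Betti number. If $L$ has a Lagrangian embedding into $\C^3$, then $L\cong(S^1\times\Sigma_g)\#Z$, where $g\ge1$ and $Z$ is a rational homology sphere.
\end{theorem}

\begin{corollary}\label{cor:two}
Neither $T^3\#T^3$ nor the connected sum of any two hyperbolic $3$-manifolds has a Lagrangian embedding into $\C^3$.
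\end{corollary}

Together with \cite{EEMS}, we get a complete answer for small Betti numbers.

\begin{corollary}\label{cor:betti}
A $3$-manifold with $b_1\le2$ has a Lagrangian embedding into $\C^3$ iff it has an $S^1\times S^2$ summand.
\end{corollary}

Our approach parallels an idea of Zhou \cite{Zho}: a Floer theory that vanishes can be twisted by a bundle, through parallel transport along moduli spaces of all dimensions, without losing the vanishing, and the bundle can be manufactured to fit the cohomology class under study. In \cite{Zho}, symplectic cohomology is twisted by a sphere bundle with prescribed Euler class. Here we twist the Floer theory of $L$, and the class is the first obstruction created by disks of Maslov index zero. Its integral over the neck is an element $r$ of the group ring, and we show that $r$ is a cyclic derivative. We have no control over which one, and no local system chosen in advance will do. Instead we solve the equation $r=0$ generically in a skew field $V$. This solution is transverse, so it survives all further corrections from holomorphic disks. The disks of Maslov index two would then produce a central element of $V$ of a kind that does not exist.

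Local systems of infinite rank were used to study the topology of Lagrangians by Damian \cite{Dam1}, and Konstantinov \cite{Kon} chose local systems of higher rank to kill the curvature of a monotone Lagrangian. Our construction of $V$ combines the rewriting process of Magnus for one-relator groups \cite{Mag} with the amalgamation techniques of Cohn \cite{Coh} and Schofield \cite{Sch}. Holomorphic curves enter only through Irie's theorem.

\begin{remark}
We do not obtain the full classification. The proof solves one equation, while $k$ summands with positive first Betti number lead to a system of $k-1$ equations. We also do not decide whether $(S^1\times\Sigma_g)\#Z$ embeds for some $Z\ne S^3$.
\end{remark}

\subsection*{Organization of the paper}
The twisted Floer theory is set up in \S\ref{s2}. The skew field $V$ is constructed in \S\ref{s3}, which is purely algebraic. The two are combined in \S\ref{s4}.

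\section{Floer theory and local systems}\label{s2}
Let $L\subset\C^3$ be a Lagrangian, with an orientation and a spin structure. A class $\beta\in H_1(L;\Z)=H_2(\C^3,L;\Z)$ has an area $\omega(\beta)$ and an even Maslov index $\mu(\beta)$. After replacing $L$ by the graph of a small closed $1$-form, we assume that $\omega$ is injective modulo torsion. Let $\Lambda$ be the Novikov field over $\C$ in the variable $T$, with valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. Signs that play no role are suppressed.

\subsection{Irie's theorem}
Let $\cL(\beta)$ be the space of free loops in the class $\beta$. Let $C(\beta,k)$ be the complex of de Rham chains \cite{Iri} on the space of Moore loops in this class with $k$ marked points besides the base point. Such a chain is given by a compactly supported form $\theta$ on an oriented manifold $U$ parametrizing a family of loops, for which the evaluation $\ev_0:U\to L$ at the base point is a submersion. The homology of $C(\beta,k)$ is $H_*(\cL(\beta);\R)$. A chain of dimension $j$ is assigned the degree $j-\mu(\beta)-k-2$. Insertion of loops at marked points makes $\fg=\bigoplus_\beta\prod_kC(\beta,k)$ a dg Lie algebra. We write $[L]$ for the class of the constant loops. Completion will mean that we allow sums involving finitely many $\beta$ below each value of $\omega$.

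\begin{theorem}[\cite{Iri}]\label{thm:irie}
There is a Maurer-Cartan element $\bx^0\in\prod_{k\ge2}C(0,k)$, whose $k=2$ component represents $\pm[L]$, such that the following holds. Projection to $k=0$ identifies the homology of $(\fg,\partial-[\bx^0,\cdot])$ with $\bigoplus_\beta H_*(\cL(\beta);\R)$. For the transferred $L_\infty$ structure, there are elements $\bx,\by,\bz$ of degrees $-1,2,1$ in the completed homology with
$$\sum_{k\ge2}\frac{1}{k!}\,l_k(\bx,\ldots,\bx)=0,\qquad \sum_{k\ge2}\frac{1}{(k-1)!}\,l_k(\by,\bx,\ldots,\bx)=\bz,$$
such that $\bx$ and $\bz-[L]$ only involve classes of positive area.
\end{theorem}

This is \cite[Theorem 1.1]{Iri} in the form in which it is derived there from the chain level statement. The element $\bx^0$ and the condition on $\bz$ are part of that statement.

We make two adjustments. First, we may assume that $\bx^0$ is the product of the family of constant loops with chains in the spaces of time parameters. A Maurer-Cartan element of this form exists because those spaces are contractible. It is gauge equivalent to the given one by induction on $k$. Indeed, the bracket with $[L]\in H_3(C(0,2))$ acts on the homologies of $C(0,1),C(0,2),\ldots$ alternately by an isomorphism and by zero, and this sequence is exact. Second, we push $\bx,\by,\bz$ to the completion of $\fg$ along the $L_\infty$ quasi-isomorphism, which respects $\beta$. The component of $\bx$ in the class $\beta$ was in $H_{1+\mu(\beta)}(\cL(\beta))$. So only classes with $\mu\ge0$ occur in $\bx$, and this remains true in $\fg$.

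\subsection{Twisted operations}
A \emph{coefficient algebra} is a nonzero unital $\C$-algebra $A$ with a homomorphism $\pi_1(L)\to A^\times$. Conjugation makes it a local system. Let $\Omega^*(L;A)$ be the complex of forms that locally take values in a finite dimensional subspace. A chain $(U,\theta)$ in $C(\beta,k)$ defines the operation
$$(\eta_1,\ldots,\eta_k)\mapsto\pm(\ev_0)_!\big(\theta\wedge h_0\,\ev_1^*\eta_1\,h_1\cdots\ev_k^*\eta_k\,h_k\big),$$
where $h_0,\ldots,h_k$ are the parallel transports along the arcs between the marked points. This is the iterated integral map of \cite{Iri0} with parallel transports inserted. By Stokes' theorem and base change for integration along fibers, it sends boundaries to commutators with the de Rham differential, and insertion of loops to composition. Hence $\bx^0+\bx$ gives a curved $A_\infty$ structure
$$\fm_k=\sum_\beta T^{\omega(\beta)}\fm_{k,\beta},\qquad\deg\fm_{k,\beta}=2-k-\mu(\beta),$$
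on $\Omega^*(L;A)\hot\Lambda_0$, whose reduction modulo $\Lambda_+$ is the de Rham algebra. It is natural in $A$. If $A$ is graded by a quotient of $H_1(L;\Z)$, compatibly with $\pi_1(L)$, then $\fm_{k,\beta}$ shifts this grading by $\beta$. Taking $A=\End(V\oplus V')$ for two local systems, we also get operations on $\Omega^*(L;\Hom(V,V'))$. Here and below, unadorned $\End,\Hom,\otimes$ are over $\C$.

Since $\mu\ge0$, the terms of Maslov index zero form a curved $A_\infty$ structure $\fn$ by themselves. For $b\in\Omega^1(L;A)\hot\Lambda_+$, we write $\fm^b,\fn^b$ for the structures obtained by inserting $b$ in all possible ways.

\begin{proposition}\label{prop:vanish}
If $\fm_0^b=0$, then $(\Omega^*(L;A)\hot\Lambda,\fm_1^b)$ is acyclic.
\end{proposition}
\begin{proof}
Insert $b$ into all inputs of the operations defined by $\by$ and $\bz$. This gives forms with $\fm_1^b(\by^b)=\pm\bz^b$ and $\bz^b\equiv\pm1$ modulo $\Lambda_+$. The chain map $\fm_2^b(\bz^b,\cdot)$ is null-homotopic over $\Lambda$ by the first property, and invertible by the second.
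\end{proof}

We transfer $\fm$ to the cohomology $H^*=H^*(L;A)$ by homological perturbation \cite[\S5.4]{FOOO}, respecting the grading of $A$ if there is one. For $\eta\in H^1\hot\Lambda_+$, we have
$$\fm_0^\eta=\kappa(\eta)+w(\eta),\qquad\kappa(\eta)=\fn_0^\eta\in H^2\hot\Lambda_+,\quad w(\eta)\in H^0\hot\Lambda_+,$$
where $w$ consists of the terms of Maslov index two. The $A_\infty$ quasi-isomorphism sends $\eta$ to a $1$-form $b(\eta)$. The leading term of $\fn_0^{b(\eta)}$ is a closed form representing the leading term of $\kappa(\eta)$. If $\fm_0^\eta=0$, then $\fm_0^{b(\eta)}=0$ and the two Floer complexes are quasi-isomorphic.

\begin{proposition}\label{prop:central}
Assume that $H^3=0$, that $\kappa(\eta)=0$, and that $\fn_1^\eta:H^1\hot\Lambda\to H^2\hot\Lambda$ is injective. Then $w(\eta)\ne0$, and its leading coefficient lies in the center of the algebra $H^0$.
\end{proposition}
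\begin{proof}
Since $\fn_1^\eta$ squares to zero, it vanishes on $H^0$. So does $\fm_1^\eta$ for degree reasons. The $A_\infty$ relation then gives $\fm_2^\eta(w(\eta),f)=\fm_2^\eta(f,w(\eta))$ for $f\in H^0$, so the leading coefficient is central. If $w(\eta)=0$, then $\fm_1^\eta$ is a differential and $1\in H^0$ is closed. It is not exact, because the image of every nonzero element of $H^1\hot\Lambda$ has a nonzero component in degree $2$. This contradicts Proposition \ref{prop:vanish}.
\end{proof}

\section{Skew fields and cyclic derivatives}\label{s3}
Fix irreducible $3$-manifolds $Y_1,Y_2$ with $b_1>0$. They are aspherical. Put $G_i=\pi_1(Y_i)$ and $\pi=G_1*G_2$. All rings in this section are $\C$-algebras, and $R^e=R\otimes R^{\op}$.

\subsection{Background}
Recall that a fir is a ring whose one-sided ideals are free of unique rank, and a semifir is one where this holds for finitely generated ideals. A square matrix is full if it does not factor through a free module of smaller rank. A matrix that becomes invertible over some skew field is full. We use the following facts.
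\begin{enumerate}[(F1)]
\item Skew fields, $\C[c]$ and group algebras of free groups are firs. The coproduct of two firs over a common skew subfield is a fir containing both, and a directed union of firs is a semifir. Universally inverting all full matrices over a semifir gives a skew field, its \emph{universal field} \cite[Chapters 4, 5]{Coh}. Consequently automorphisms of the semifir, and derivations into bimodules over the universal field, extend uniquely to the universal field.
\item Let $E$ be a skew field and $M=\End(E)$. For a bimodule $N$ we have $\Hom_{E^e}(N,M)=\Hom_E(N,E)$, which is exact and faithful in $N$. In particular, $h\in E^e$ acts surjectively on $M$ if $\xi h\ne0$ for all $\xi\ne0$. For a homomorphism $R\to E$, the Hochschild cohomology $HH^j(R;M)=\Ext_R^j(E,E)$ is the $E$-dual of $\Tor_j^R(E,E)$. Thus $\Tor_1^R(E,E)=0$ iff all derivations $R\to M$ are inner. This holds whenever $R$ is a skew field.
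\item If $R$ is a fir and $\Tor_1^R(E,E)=0$, then the skew subfield of $E$ generated by $R$ is the universal field. Indeed, it is a universal localization of $R$ by \cite[Theorem 6.1]{KS}, necessarily at full matrices. This way of recognizing universal fields also appears in \cite{Jai}.
\item A group $G$ is locally indicable if its nontrivial finitely generated subgroups map onto $\Z$. For such a group, the division closure $\cD(G)$ of $\C G$ in the algebra of operators affiliated with the group von Neumann algebra is a skew field \cite{JL}. For $H\le G$, the skew subfield generated by $\C H$ is $\cD(H)$, and coset representatives are linearly independent over it. So if $H$ is normal, $\cD(G)$ is the crossed product of $\cD(H)$ with $G/H$ when $G/H$ is finite, and is the Ore field of this crossed product when $G/H\cong\Z$. The ring $\cD(G)\otimes\cD(G')^{\op}$ embeds in $\cD(G\times G')$, hence is a domain. For a free group, $\cD(G)$ is the universal field of $\C G$ \cite{Lin}.
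\end{enumerate}
We call a group \emph{admissible} iff it embeds in $\pi*\Phi$ for a countable free group $\Phi$. The groups $G_i$ are locally indicable \cite{BRW}, hence so are admissible groups.

\begin{proposition}\label{prop:tor}
Let $G$ be admissible and $\Phi$ a countable free group.
\begin{enumerate}
\item $\Tor_j^{\C G}(\cD(G),\cD(G))=0$ for $j>0$.
\item $\cD(G*\Phi)$ is the universal field of $\cD(G)*_\C\C\Phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Property (1) holds for free groups by (F1), (F2) and (F4), and it passes to directed unions. It passes from a normal subgroup $H$ to $G$ if $G/H$ is finite or cyclic. This is because $\cD(G)$ is flat over $\cD(H)\otimes_{\C H}\C G$, and
$$\Tor_j^{\C G}(\cD(H)\otimes_{\C H}\C G,\cD(G))=\Tor_j^{\C H}(\cD(H),\cD(G))=0.$$
Now map the ambient free product to $\Z$, nontrivially on both $G_i$. Finitely generated subgroups of the kernel are $3$-manifold groups of cohomological dimension at most two. Such groups are virtually free-by-cyclic by Kielak-Linton \cite[Theorem 1.1]{KL}. This proves (1). A derivation of $\cD(G)*_\C\C\Phi$ is determined by its restriction to $G*\Phi$. So (2) follows from (1) for $G*\Phi$, together with (F2) and (F3).
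\end{proof}

\subsection{Regular relations}
Let $P\ne1$ be admissible. Put $D=\cD(P)$, $K_x=\cD(P*\langle x\rangle)$ and $K_y=\cD(P*\langle y\rangle)$.

\begin{definition}
A relation over $P$ is an element $r=\sum_j\alpha_j\otimes\alpha_j'$ of $\C[P*\langle x\rangle]\otimes_{\C P}\C[P*\langle y\rangle]$. It is regular iff the map $K_x\otimes K_y^{\op}\to K_x\otimes_DK_y$, $\xi\mapsto\xi\cdot r$, is injective.
\end{definition}

Let $E$ be a skew field containing $D$, let $M=\End(E)$, and let $M^D$ be the commutant of $D$. Given values $x,y\in E^\times$, we write
$$r\langle f\rangle=\sum_j\alpha_jf\alpha_j'\in M,\qquad f\in M^D.$$
For $\phi\in\C[P*\langle y\rangle]$, define $\partial_y\phi\in\C[P*\langle y\rangle]^e$ by the rule $\delta\phi=\partial_y\phi\cdot\delta y$ for derivations $\delta$ vanishing on $P$. If $D$ and $y$ generate a copy of $K_y$ in $E$, then
\begin{gather}
M^D\to M,\quad f\mapsto[f,y],\quad\text{is onto},\label{eq:free}\\
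\xi\cdot\partial_y\phi\ne0\quad\text{for }\phi\notin\C P\text{ and }0\ne\xi\in E^e.\label{eq:nzd}
\end{gather}
For \eqref{eq:free}, Proposition \ref{prop:tor} gives a derivation of $K_y$ that vanishes on $D$ and has any prescribed value on $y$, and this derivation is inner. For \eqref{eq:nzd}, note that $\partial_y\phi$ sends $1\otimes y-y\otimes1$ to $1\otimes\phi-\phi\otimes1\ne0$ in $K_y\otimes_DK_y$. So it is a nonzero element of the domain $K_y^e$, over which $E^e$ is free.

\begin{proposition}\label{prop:sep}
If $\psi,\phi\notin\C P$, then the relation $r=\psi\otimes1+1\otimes\phi$ is regular.
\end{proposition}
\begin{proof}
Map the fir $R=D*_\C\C[c]$ to $K_y$ by $c\mapsto-\phi$, and to $K_x$ by $c\mapsto\psi$. A derivation $R\to\End(K_y)$ vanishes on $D$ after subtracting an inner one, and is then determined by its value on $c$. By \eqref{eq:free}, \eqref{eq:nzd} and (F2), every value has the form $[f,\phi]=\partial_y\phi\cdot[f,y]$ with $f$ commuting with $D$. So all derivations are inner. By (F3), $K_y$ contains the universal field $F$ of $R$, and $\Tor_1^R(F,F)=0$. The same holds for $K_x$, hence $\Tor_1^R(K_x,K_y)=0$. The bimodule resolution $0\to R\otimes R\to R\otimes_DR\to R\to0$ identifies this group with the kernel of $\xi\mapsto\xi\cdot r$.
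\end{proof}

\begin{proposition}\label{prop:reg}
Let $r$ be a relation over $P$.
\begin{enumerate}
\item If $r$ is regular, then $R_r=(K_x*_DK_y)/(\sum\alpha_j\alpha_j')$ is a fir. For every skew field $E\supset R_r$, the map $r\langle\cdot\rangle:M^D\to M$ is onto.
\item If $r\langle\cdot\rangle$ is onto for some $E\supset D$ and some $x,y\in E^\times$, then $r$ is regular.
\end{enumerate}
\end{proposition}
\begin{proof}
By (F2), $r\langle\cdot\rangle$ is onto iff $E^e\to E\otimes_DE$, $\xi\mapsto\xi\cdot r$, is injective. In (1), this follows from regularity by extension of scalars. For the rest of (1), we use Schofield's bimodule amalgamation \cite[Chapter 13]{Sch}: if $N\ne0$ is a bimodule over skew fields $K,K'$ generated by an element $n$, then the ring generated by $K,K'$, subject to $\sum k_ik_i'=0$ whenever $\sum k_ink_i'=0$, is a fir. We apply it to the quotient $N$ of $K_x\otimes_DK_y$ by the bimodule generated by $r$, with $n=1\otimes1$. That bimodule is free over a domain, while $1\otimes1$ is killed by $\gamma\otimes1-1\otimes\gamma$ for $1\ne\gamma\in P$. Hence $N\ne0$.

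For (2), let $B=D*_\C\C[y^{\pm1}]$. Multiplication with $r$ is a map $E\otimes B\to E\otimes_DB$ of free right $B$-modules, and it becomes injective over $E$. So every finite set of its columns has a maximal square submatrix that is invertible over $E$. This submatrix is full, hence invertible over $K_y$. Therefore $E\otimes K_y\to E\otimes_DK_y$ is injective. The same argument on the left replaces $E$ by $K_x$.
\end{proof}

Suppose $K_q$, $q\in\Z$, are skew fields such that each pair $(K_q,K_{q+1})$ is the pair $(K_x,K_y)$ of a regular relation $r_q$. The coproduct of the rings $R_{r_q}$, amalgamated along the $K_q$, is a semifir by (F1). We call its universal field the \emph{field of the chain} $(K_q,r_q)$.

\begin{proposition}\label{prop:moves}
Let $r$ be a relation over $P$. It is regular in each of the following cases.
\begin{enumerate}
\item $r$ is defined and regular over a nontrivial subgroup $P_0\le P$.
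\item For some surjection $\nu':P\to\Z$, extended by $\nu'(x)=\nu'(y)=0$, the part $r^{\rm top}$ of highest degree is regular.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $D_0=\cD(P_0)$, let $R_r$ be the fir defined over $P_0$, and let $E$ be the universal field of $R_r*_{D_0}D$. Given $m\in M$, choose $f\in M^{D_0}$ with $r\langle f\rangle=m$. The derivation which is zero on $R_r$ and $[f,\cdot]$ on $D$ extends to $E$, so it equals $[f',\cdot]$ for some $f'$. Then $f-f'\in M^D$, and $r\langle f'\rangle=f'\sum\alpha_j\alpha_j'=0$. Hence Proposition \ref{prop:reg}(2) applies.

(2) Choose $s\in P$ of degree $1$. Let $D',K_x',K_y'$ be the skew fields of the kernels of $\nu'$. Assume $\xi\cdot r=0$ with $\xi\ne0$. After clearing denominators, $\xi\in K_x'[s^{\pm1}]\otimes K_y'[s^{\pm1}]^{\op}$. The graded module
$$K_x'[s^{\pm1}]\otimes_{D'[s^{\pm1}]}K_y'[s^{\pm1}]=(K_x'\otimes_{D'}K_y')[s^{\pm1}]$$
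injects into $K_x\otimes_DK_y$, since Laurent expansion maps the latter to $(K_x'\otimes_{D'}K_y')((s))$. So we can take the part of highest degree, and we get $\xi^{\rm top}\cdot r^{\rm top}=0$, a contradiction.
\end{proof}

\subsection{Cyclic derivatives}
Let $\gamma=u_1v_1\cdots u_mv_m$ with letters $1\ne u_j\in G_1$ and $1\ne v_j\in G_2$. We define
$$\cyc(\gamma)=\sum_{j=1}^m\big(u_jv_j\cdots u_{j-1}v_{j-1}-v_ju_{j+1}\cdots v_{j-1}u_j\big)\in\C\pi,$$
the alternating sum of its $2m$ rotations. A \emph{homogeneous cyclic derivative} is a nonempty sum $r=\sum c_\gamma\cyc(\gamma)$, with $c_\gamma\ne0$, over pairwise non-conjugate words that have the same nonzero class in $H_1(\pi;\Q)$. No cancellation occurs in this sum. By a \emph{subword} we mean a possibly empty subword of one of its monomials.

Fix such an $r$. After exchanging the two factors if necessary, there is a homomorphism $\nu:\pi\to\Z$ that vanishes on $G_2$ and takes the value $d>0$ on the words of $r$. Let $\Pi=(\pi\times\langle t\rangle)*\langle g\rangle$ and $g_p=t^pgt^{-p}$. Let $\Phi_I$ be the free group on the $g_p$ with $p\in I$, so that $\Pi=(\pi*\Phi_\Z)\rtimes\langle t\rangle$. Define
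$$\rho:\pi\to\Pi,\qquad\rho(u)=ut^{\nu(u)}\ \ (u\in G_1),\qquad\rho(v)=gvg^{-1}\ \ (v\in G_2).$$
Then $\rho(r)=r_0t^d$. Here $r_0$ is obtained from $r$ by replacing each letter $v\in G_2$ with $g_pvg_p^{-1}$, where $p$ is the value of $\nu$ on the prefix preceding that letter. Let $p_-\le0$ and $p_+\ge d$ be the smallest and largest values of $\nu$ on subwords. Passing to complementary subwords gives $p_-+p_+=d$. Since all rotations occur in $r$, both $g_{p_-}$ and $g_{p_+}$ occur in $r_0$.

\begin{proposition}\label{prop:cyc}
With $x=g_{p_-}$ and $y=g_{p_+}$, the element $r_0$ has the form $\sum\alpha_j\alpha_j'$ for a regular relation $\sum\alpha_j\otimes\alpha_j'$ over $\pi*\Phi_{[p_-+1,p_+-1]}$.
\end{proposition}
\begin{proof}
Assume first that $p_-<0$. A monomial containing $x$ before $y$ has a subword with $\nu=p_+-p_->p_+$. A monomial containing $y$ before $x$ has a subword with $\nu=p_--p_+<p_-$. Both are impossible, so Proposition \ref{prop:sep} applies.

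Now assume $p_-=0$, so that $p_+=d$ and all letters have $\nu\ge0$. In each monomial, every $x$ precedes every $y$. Thus $r_0$ defines a relation, which we denote by the same symbol. We show that it is regular over $P=G_1*H*\Phi_{[1,d-1]}$ for every subgroup $H\le G_2$ containing the letters from $G_2$. The proof is by induction on the number of words $\gamma$. By Proposition \ref{prop:moves}(1), we may assume that these letters generate $H$. Then there is a surjection $\nu':H\to\Z$ that is positive on some letter. Extend it by zero on the other factors of $P$. If $\nu'(\gamma)$ is not the same for all words, we conclude by induction and Proposition \ref{prop:moves}(2). So assume $\nu'(\gamma)=d'$ for all words. This includes the case of a single word.

We rewrite a second time. Let $s$ be a new variable commuting with $P$, substitute $\gamma\mapsto\gamma s^{\nu'(\gamma)}$ for $\gamma\in P$, and put $x_i=s^ixs^{-i}$ and $y_j=s^{j+d'}ys^{-j-d'}$. Then $r_0$ becomes $r_0's^{d'}$, where $r_0'$ is an expression in $P$ and the $x_i,y_j$. In a monomial, each index $i$ is the value of $\nu'$ on a prefix with $\nu=0$. Each index $j$ is the value of $-\nu'$ on a suffix with $\nu=0$. Let $e>0$ be the largest value of $\nu'$ on subwords with $\nu=0$. Then $i\le e$ and $j\ge-e$. Both bounds are attained, as one sees by rotating an extremal subword to the beginning and to the end. No monomial contains both $x_e$ and $y_{-e}$. Indeed, the corresponding prefix and suffix are disjoint because $d>0$, and a rotation would join them into a subword with $\nu=0$ and $\nu'=2e$.

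Put $r_q'=s^qr_0's^{-q}$ and
$$K_q=\cD\big(P*\langle x_i:i<q+e\rangle*\langle y_j:j\ge q-e\rangle\big).$$
By Proposition \ref{prop:sep}, $r_q'$ is a regular relation between $K_q$ and $K_{q+1}$ in the two variables $y_{q-e}$ and $x_{q+e}$. Let $E_0$ be the field of this chain. The shift of indices is an automorphism of $E_0$. Let $E$ be the Ore field of the associated skew Laurent ring $E_0[s^{\pm1}]$. It contains $\cD((P\times\langle s\rangle)*\langle y\rangle)$. So the substitution $\gamma\mapsto\gamma s^{\nu'(\gamma)}$ embeds $D=\cD(P)$ in $E$, in such a way that $D$ and $y$ generate a copy of $K_y$. We have $\sum\alpha_j\alpha_j'=r_0's^{d'}=0$ in $E$. Hence for $f\in M^D$,
$$r_0\langle f\rangle=\sum_j\alpha_j[f,\alpha_j']=h\cdot[f,y],\qquad h\cdot m:=\sum_{j\ge-e}\Big(\partial_{y_j}r_0'\cdot\big(s^{j+d'}ms^{-j-d'}\big)\Big)s^{d'}.$$
The element $h$ lies in $E_0[s^{\pm1}]^e$. Its part of lowest degree in the first factor is $\partial_{y_{-e}}r_0'$, up to units. By \eqref{eq:nzd} we get $\xi h\ne0$ for all nonzero $\xi\in E_0[s^{\pm1}]^e$, and then for all nonzero $\xi\in E^e$ by clearing denominators. So $r_0\langle\cdot\rangle$ is onto by (F2) and \eqref{eq:free}, and Proposition \ref{prop:reg}(2) finishes the proof.
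\end{proof}

We can now construct the local system. We identify $H^1(\pi;M)$ with the derivations $\C\pi\to M$ modulo inner ones.

\begin{proposition}\label{prop:V}
Let $r$ be a homogeneous cyclic derivative. Grade $\C\pi$ by the parity of a homomorphism $\chi:\pi\to\Z$. Then there is a $\Z/2$-graded skew field $V$, generated by the image of a graded homomorphism $\rho:\C\pi\to V$ with $\rho(r)=0$, such that the following holds.
\begin{enumerate}
\item $H^j(G_i;\End(V))=0$ for $j>0$ and $i=1,2$.
\item The map $H^1(\pi;\End(V))\to\End(V)$, $[\delta]\mapsto\delta r$, is bijective.
\item Every central element of $V$ is even.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $K_q=\cD(\pi*\Phi_{[q+p_-,q+p_+-1]})$ and $r_q=t^qr_0t^{-q}$. This is a chain by Proposition \ref{prop:cyc}. Let $E_0$ be its field, and let $E$ be the Ore field of $E_0[t^{\pm1}]$, where $t$ acts by the shift. Then $\Pi$ maps to $E^\times$ and $\rho(r)=0$ in $E$. Let $V\subset E$ be the skew subfield generated by $\rho(\C\pi)$. Since $E\supset\cD(\pi\times\langle t\rangle)$, the skew subfield $D_i\subset V$ generated by $\rho(\C G_i)$ is a copy of $\cD(G_i)$. Now (1) follows from Proposition \ref{prop:tor} and (F2).

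For $i=1,2$, let $\iota_i$ multiply each $\gamma\in G_i$ by $(-1)^{\chi(\gamma)}$ and fix the other factor, $g$ and $t$. It acts on each $K_q$ by (F4), and it sends $r_q$ to $\pm r_q$ by homogeneity. So it acts on $E$ and on $V$. The involution $\iota_1\iota_2$ defines the grading.

As $\End(V)$ is a direct summand of the bimodule $M=\End(E)$, it suffices to prove (2) for $M$. Let $f\in M$ commute with $\pi*\Phi_{[p_-+1,p_+-1]}$. The group $\Pi$ is an HNN extension of $\pi*\Phi_{[p_-,p_+]}$ with stable letter $t$. Hence it has a derivation $\delta$ with
$$\delta=0\text{ on }\pi*\Phi_{[p_-,p_+-1]},\qquad\delta=[f,\cdot]\text{ on }\pi*\Phi_{[p_-+1,p_+]},\qquad\delta t=ft.$$
We have $\delta(\rho(r))=r_0\langle f\rangle t^d$, so surjectivity follows from Proposition \ref{prop:reg}(1).

For injectivity, let $\delta$ be a derivation of $\C\pi$ with $\delta r=0$. It is inner on each factor, since (1) also holds for $M$. So we may assume that it is zero on $G_1$ and $[f,\rho(\cdot)]$ on $G_2$. Then $\delta=\delta'\circ\rho$, where $\delta'$ is the derivation of $\Pi$ that vanishes on $\pi\times\langle t\rangle$ and has $\delta'g=fg$. By Proposition \ref{prop:tor}(2), $\delta'$ extends to each $K_q$. It kills all $r_q$, so it extends to $E_0$. The extension commutes with conjugation by $t$, by uniqueness. Hence $\delta'$ extends to $E$, and is therefore inner.

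For (3), let $C_*$ be the cellular chain complex of the universal cover of $Y_1\vee Y_2$, and map $\pi$ to $V^e$ by $\gamma\mapsto\rho(\gamma)\otimes\rho(\gamma)^{-1}$. The complex $V^e\otimes_{\C\pi}C_*$ computes $\Tor^{\C\pi}_*(V,V)$. This is $V$ in degree $0$. By (1), (2) and (F2), it is free of rank one over $V^e$ in degree $1$ and zero in higher degrees. Adding one free generator in degree $2$ therefore gives a free resolution of the bimodule $V$. Using Poincar\'e duality for $Y_1$ and $Y_2$, we obtain
$$\Ext^3_{V^e}(V,V^e)=H^3(\pi;V^e)\cong(V\otimes_{D_1}V)\oplus(V\otimes_{D_2}V).$$
Let $w\in V$ be central. The central element $w\otimes1-1\otimes w$ of $V^e$ kills $V$, so it kills this group. Hence $w\otimes1=1\otimes w$ in $V\otimes_{D_i}V$, which means that $w\in D_1\cap D_2$. Since $\iota_2$ fixes $D_1$ and $\iota_1$ fixes $D_2$, the element $w$ is even.
\end{proof}

\section{Proof of the main theorem and applications}\label{s4}
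\subsection{The first obstruction}
Assume that $L=Y_1\#Y_2\#Z$ is a Lagrangian in $\C^3$, where $Y_1,Y_2$ are as in \S\ref{s3} and $Z$ is a rational homology sphere. We only use local systems $M$ that factor through $\pi=G_1*G_2$, so $Z$ does not contribute to their cohomology. Put the base point on a sphere $S$ separating $Y_1$ from $Y_2\#Z$. Then $H^1(L;M)=H^1(\pi;M)$, and the pair $(L,S)$ gives the exact sequence
\begin{equation}\label{eq:les}
0\to\bigoplus_iH^2(G_i;M)\to H^2(L;M)\xrightarrow{\int_S}M\to\bigoplus_iH^3(G_i;M)\to H^3(L;M)\to0.
\end{equation}
Here $H^3(G_i;M)$ is the space of coinvariants $M_{G_i}$, and $M$ maps to it by the projection, up to sign.

Let $V_0=\C\pi$, graded by $H_1(L;\Z)$ modulo torsion. Let $A_0\subset\End(V_0)$ be spanned by the homogeneous endomorphisms. Each graded piece of $A_0$ is a direct summand of the coinduced module $\End(V_0)$. So $A_0$ has no higher cohomology over $\pi$, $G_1$ or $G_2$. Therefore $H^1(L;A_0)=H^3(L;A_0)=0$ and $H^0(L;A_0)=(\C\pi)^{\op}$. The coefficients of $T^{\omega(\beta)}$ in $\kappa(0)$ and $w(0)$ have degree $\beta\ne0$, while the center of $\C\pi$ is $\C$. Hence Proposition \ref{prop:central} forces $\kappa(0)\ne0$. With $b_0=b(0)$, we can write
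$$\fn_0^{b_0}=T^\lambda o_0+\ldots,\qquad\lambda>0,\qquad\int_So_0\ne0,$$
where dots stand for higher powers of $T$. This one class controls the obstructions for all local systems.

\begin{proposition}\label{prop:natural}
The endomorphism $\int_So_0$ of $V_0$ is left multiplication by a nonzero homogeneous element $r\in\C\pi$ of nonzero degree. Let $V$ be a $\C\pi$-module. Let $b\in\Omega^1(L;\End(V))\hot\Lambda_+$ satisfy $\fn_0^b=T^\ell o+\ldots$ with $0<\ell\le\lambda$, where $o$ may be zero. Then $\int_So=0$ if $\ell<\lambda$, and $\int_So$ is the action of $r$ on $V$ if $\ell=\lambda$.
\end{proposition}
\begin{proof}
Let $\mathsf d$ be the operation $\fn_1$ on $\Omega^*(L;\Hom(V_0,V))\hot\Lambda_0$, deformed by $b$ and $b_0$. By the $A_\infty$ relation, $\mathsf d^2$ is divisible by $T^\ell$. Let $f_0:V_0\to V$ be a module map, i.e.\ a flat section. Suppose $f=f_0+\ldots$ is a $0$-form such that the leading term of $\mathsf df$ has order less than $\ell$. This term is closed. It is then exact, as $H^1(L;\Hom(V_0,V))=0$, so we can remove it by correcting $f$. After finitely many steps, $\mathsf df$ is divisible by $T^\ell$.

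Now take the coefficient of $T^\ell$ in the $A_\infty$ relation for $f$. It says that $of_0$ is exact if $\ell<\lambda$, and that $of_0-f_0o_0$ is exact if $\ell=\lambda$. We integrate over $S$. The case $(V,b)=(V_0,b_0)$ shows that $\int_So_0$ commutes with right multiplications, which is the first claim. The second follows by evaluating at $1\in V_0$, since $f_0(1)\in V$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:shape}
The element $r$ is a homogeneous cyclic derivative.
\end{proposition}
\begin{proof}
Let $A_i=\End(\cD(G_i))$ and $A=A_1*_\C A_2\supset\C\pi$. Choose complements $\bar A_i$ of $\C$ in $A_i$ that contain $G_i\setminus\{1\}$. As an $A_1$-bimodule, $A=A_1\oplus(A_1\otimes U\otimes A_1)$. Here $U$ is the sum of the alternating tensor products of $\bar A_1,\bar A_2$ that begin and end with $\bar A_2$. By Proposition \ref{prop:tor} and Poincar\'e duality,
$$H^2(G_1;A_1)=0,\qquad H^2(G_1;A_1\otimes A_1)=\Tor_1^{\C G_1}(A_1,A_1)=0.$$
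So $H^2(G_1;A)=0$, and likewise for $G_2$. By \eqref{eq:les}, $\int_S$ is injective on $H^2(L;A)$. Take the $1$-form $b(0)$ for the coefficient algebra $A$, and apply Proposition \ref{prop:natural} through the inclusion $A\subset\End(A)$. We find that $\kappa(0)$ has no terms of order less than $\lambda$, and that $r\in A$ lies in the image of $\int_S$. Hence $r$ maps to zero in $A_{G_1}$ and in $A_{G_2}$.

The map $A\to A_1\otimes U$ that is zero on $A_1$ and sends $a\otimes\sigma\otimes a'$ to $a'a\otimes\sigma$ factors through $A_{G_1}$. It sends the $G_1$-conjugation orbits in $\pi\setminus G_1$ to linearly independent vectors. So the coefficients of $r$ add up to zero on each such orbit. The same holds for the $G_2$-orbits in $\pi\setminus G_2$.

Fix $\gamma\ne1$. The conjugates of $\gamma$ are the edges of a bipartite graph whose vertices are their $G_1$-orbits and their $G_2$-orbits. This graph is the quotient of the Bass-Serre tree by the centralizer of $\gamma$. The coefficients of $r$ form a finite $1$-chain on it. If $\gamma$ is conjugate into some $G_i$, the centralizer fixes a vertex and the graph is a tree. The boundary of the chain vanishes at all vertices but one, hence everywhere, so the chain is zero. Otherwise the chain is a cycle, and the centralizer is infinite cyclic and translates the axis of $\gamma$. The graph then has a unique embedded circle, which consists of the rotations of the cyclically reduced form of $\gamma$. So the chain is a multiple of their alternating sum. Finally, $1$ does not occur in $r$, because $r$ has nonzero degree.
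\end{proof}

\subsection{Two summands}
\begin{proposition}\label{prop:two}
The manifold $Y_1\#Y_2\#Z$ has no Lagrangian embedding into $\C^3$.
\end{proposition}
\begin{proof}
Assume otherwise, and let $r,\lambda$ be as above. Let $V$ be given by Proposition \ref{prop:V} for $\chi=\mu/2$. We use the $\Z/2$-graded coefficient algebra $A=\End(V)$. By \eqref{eq:les}, $H^3=0$ and $\int_S:H^2\to A$ is bijective. Since $\rho(\C\pi)$ generates $V$, we have $H^0=V^{\op}$. Write
$$\kappa(\eta)=\sum_{\ell,k}T^\ell\kappa_{\ell,k}(\eta),$$
where $\kappa_{\ell,k}:H^1\to H^2$ is a homogeneous polynomial map of degree $k$.

We claim that $\kappa_{\ell,k}=0$ for $\ell<\lambda$. If not, take the lexicographically smallest $(\ell,k)$ with $\kappa_{\ell,k}(\eta_1)\ne0$ for some $\eta_1\in H^1$. For small $c>0$, the leading term of $\kappa(T^c\eta_1)$ is $T^{\ell+kc}\kappa_{\ell,k}(\eta_1)$, and $\ell+kc<\lambda$. This contradicts Proposition \ref{prop:natural}. The same proposition gives $\kappa_{\lambda,0}=0$, because $\rho(r)=0$.

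Next we compute $\kappa_{\lambda,1}$. Let $\eta_1\in H^1$ be represented by a derivation $\delta$, and extend scalars to $\C[\varepsilon]/(\varepsilon^2)$. Then $b=b(\varepsilon\eta_1)$ is defined, and $\fn_0^b=T^\lambda\varepsilon o+\ldots$, where $o$ represents $\kappa_{\lambda,1}(\eta_1)$. Modulo $\Lambda_+$, the form $b$ is $\varepsilon$ times a closed form representing $\eta_1$. So deforming by $b$ amounts, modulo $\Lambda_+$, to replacing $V$ with the local system $V[\varepsilon]$ with holonomy $\rho\pm\varepsilon\delta$. The proof of Proposition \ref{prop:natural} uses only the $A_\infty$ relation and the reduction modulo $\Lambda_+$. It therefore shows that $\varepsilon\int_So$ is the action of $r$ on $V[\varepsilon]$. That is,
$$\int_S\kappa_{\lambda,1}(\eta_1)=\pm\delta r.$$
By Proposition \ref{prop:V}(2), $\kappa_{\lambda,1}$ is bijective. It preserves parity, as it has Maslov index zero.

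For small $c>0$, the map $\eta\mapsto\eta-\kappa_{\lambda,1}^{-1}(T^{-\lambda}\kappa(\eta))$ is therefore a contraction of the even part of $H^1\hot T^c\Lambda_0$. Its fixed point $\eta$ satisfies $\kappa(\eta)=0$. On $H^1$, the operator $\fn_1^\eta$ is the derivative of $\kappa$ at $\eta$. This is $T^\lambda\kappa_{\lambda,1}+\ldots$, which is injective. By Proposition \ref{prop:central}, the leading coefficient of $w(\eta)$ is a nonzero central element of $V$. It is odd, because $\eta$ is even and $w$ has Maslov index two. This contradicts Proposition \ref{prop:V}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All prime summands of $L$ are irreducible, and those with $b_1=0$ add up to a rational homology sphere $Z$. There is at least one further summand by \cite{Gro}, and there cannot be two by Proposition \ref{prop:two}. So $L=Y\#Z$ with $Y$ aspherical. We now adapt Fukaya's argument for the prime case.

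Put $G=\pi_1(Y)$, and let $A\subset\End(\C G)$ be spanned by the homogeneous endomorphisms. Then $H^*(L;A)$ is $(\C G)^{\op}$, concentrated in degree $0$. By Proposition \ref{prop:central}, $\C G$ has a nonzero central element that is homogeneous of Maslov index two. So some $\gamma\in G$ with $\mu(\gamma)=2$ has a centralizer $C$ of finite index. With $N=\ker\mu$, we have $G=N\rtimes\langle\gamma\rangle$ and $C=(C\cap N)\times\langle\gamma\rangle$. Hence $N$ is finitely generated. By Stallings \cite{Sta}, $Y$ fibers over $S^1$ with fiber a surface $\Sigma_g$ whose fundamental group is $N$. The element $\gamma$ centralizes a subgroup of finite index in $N$. Since roots in an orientable surface group are unique, it centralizes $N$. So the monodromy is isotopic to the identity, and $Y\cong S^1\times\Sigma_g$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:two} and \ref{cor:betti}]
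The manifolds in Corollary \ref{cor:two} satisfy the hypotheses of Theorem \ref{thm:main}. By uniqueness of the prime decomposition, they are not of the form given there. If $b_1(L)\le2$, then at most two prime summands have positive first Betti number, while $b_1(S^1\times\Sigma_g)\ge3$ for $g\ge1$. So a Lagrangian embedding of $L$ forces an $S^1\times S^2$ summand. Conversely, every $3$-manifold with such a summand embeds by \cite{EEMS}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRW} S. Boyer, D. Rolfsen, B. Wiest, \emph{Orderable 3-manifold groups}, Ann. Inst. Fourier 55 (2005).
\bibitem{Coh} P. M. Cohn, \emph{Skew fields: theory of general division rings}, Cambridge University Press, 1995.
\bibitem{Dam1} M. Damian, \emph{Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment. Math. Helv. 87 (2012).
\bibitem{Dam2} M. Damian, \emph{On the topology of monotone Lagrangian submanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
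\bibitem{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013).
\bibitem{EGH} Y. Eliashberg, A. Givental, H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000).
\bibitem{EK} J. D. Evans, J. K\k{e}dra, \emph{Remarks on monotone Lagrangians in $\C^n$}, Math. Res. Lett. 21 (2014).
\bibitem{Fuk} K. Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in: Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006.
\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).
\bibitem{Iri0} K. Irie, \emph{A chain level Batalin-Vilkovisky structure in string topology via de Rham chains}, Int. Math. Res. Not. (2018).
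\bibitem{Iri} K. Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. 13 (2020).
\bibitem{Jai} A. Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. 27 (2021).
\bibitem{JL} A. Jaikin-Zapirain, D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).
\bibitem{KL} D. Kielak, M. Linton, \emph{Group rings of three-manifold groups}, Proc. Amer. Math. Soc. 152 (2024).
\bibitem{Kon} M. Konstantinov, \emph{Higher rank local systems in Lagrangian Floer theory}, arXiv:1701.03624.
\bibitem{KS} H. Krause, J. \v{S}\v{t}ov\'{\i}\v{c}ek, \emph{The telescope conjecture for hereditary rings via Ext-orthogonal pairs}, Adv. Math. 225 (2010).
\bibitem{Li} S. Li, \emph{The topology of Lagrangian submanifolds via open-closed string topology}, arXiv:2604.08481.
\bibitem{Lin} P. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993).
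\bibitem{Mag} W. Magnus, \emph{\"Uber diskontinuierliche Gruppen mit einer definierenden Relation (Der Freiheitssatz)}, J. Reine Angew. Math. 163 (1930).
\bibitem{Sch} A. H. Schofield, \emph{Representations of rings over skew fields}, London Math. Soc. Lecture Note Ser. 92, 1985.
\bibitem{Sta} J. Stallings, \emph{On fibering certain 3-manifolds}, in: Topology of 3-manifolds and related topics, Prentice-Hall, 1962.
\bibitem{Zho} Z. Zhou, \emph{On the cohomology ring of symplectic fillings}, arXiv preprint, 2019.
\end{thebibliography}
\end{document}
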